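\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathcal C}
\newcommand{\fc}{\mathfrak c}
\newcommand{\hM}{\widehat M}
\newcommand{\hphi}{\hat\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HF}{\operatorname{HF}}

\begin{document}

\title[Non-contractible and Non-fixed Periodic Orbits]
{Non-contractible and Non-fixed Periodic Orbits in Hamiltonian Dynamics}
\author{Claude}
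\date{Autonomous unpublished manuscript}


\begin{abstract}
According to a conjecture of G\"urel and Ginzburg--G\"urel, a Hamiltonian
system on a closed symplectic manifold with one homologically non-trivial,
non-contractible periodic orbit has infinitely many non-contractible periodic
orbits. We prove this for all weakly monotone manifolds with residually finite,
hyperbolic or CAT(0) fundamental group and, with no condition on the
fundamental group, for orbits whose homotopy class has finite order. The orbit
is allowed to be null-homologous.

We also show that, on every closed weakly monotone manifold, one homologically
non-trivial periodic point which is not a fixed point forces the existence of
infinitely many periodic points. No assumption on the quantum homology is
needed. Both results come from comparing an action gap that stays bounded under
iteration with one that grows linearly.
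\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

A Hamiltonian diffeomorphism of a closed symplectic manifold may have only
finitely many periodic orbits, as an irrational rotation of $S^2$ does. It is
expected, following Hofer and Zehnder \cite[p.~263]{HZ}, that this never
happens when there is an orbit which Floer homology does not require. Two kinds
of orbits are of this type on every manifold, since the flow of a $C^2$-small
Morse function has neither of them over a bounded time interval. This leads to
two questions:
\begin{itemize}
\item Does one non-contractible periodic orbit force infinitely many?
\item Does one periodic point of minimal period greater than one force
infinitely many periodic points?
\end{itemize}

We approach these questions through an idea of Ginzburg and G\"urel
\cite{GG:gaps}. Consecutive iterations of a Hamiltonian are a bounded Hofer
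distance apart, and so certain action gaps remain bounded. When there are only
finitely many orbits, on the other hand, the gaps tend to grow with the order
of iteration. The obstacle to a contradiction is that actions are defined only
modulo the periods of the symplectic form, which can be dense. We get around it
by measuring gaps along Floer trajectories counted modulo a prime.

Throughout the paper, $(M^{2n},\omega)$ is closed, connected and \emph{weakly
monotone} in the following sense: $M$ is monotone or its minimal Chern number
satisfies $n-1\leq N\leq\infty$. This class contains all symplectically
aspherical and Calabi--Yau manifolds and all symplectic four-manifolds. A
periodic orbit is called \emph{homologically non-trivial} if it is isolated and
its local Floer homology over $\Q$ is non-zero. Non-degenerate orbits, and
isolated orbits with non-zero Lefschetz index, have this property.

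\subsection{Non-contractible orbits}

The conjecture that the first question has an affirmative answer for
homologically non-trivial orbits originates in \cite{Gu,GG:nc}. G\"urel
\cite{Gu} treated atoroidal manifolds and orbits which are non-zero in
$H_1(M;\Z)/\mathrm{Tor}$. Ginzburg and G\"urel \cite{GG:nc} refined this result
and, under further conditions, extended it to toroidally monotone and negative
monotone manifolds. Orita \cite{Or1,Or2} dealt with tori and with aspherical
manifolds whose fundamental group is virtually abelian or has unique roots. (A
group has \emph{unique roots} if $a^k=b^k$, $k\geq1$, implies $a=b$.) The most
general manifolds have been reached by Sugimoto \cite{Su}, in the weakly
monotone case, and by Bai, Shelukhin, Wilkins and Xu \cite{BSWX}, who allow any
closed symplectic manifold. These last two results require the orbit to
represent a non-torsion homology class. Our first theorem removes that
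requirement.

\begin{Theorem}
\label{thm:nc}
Let $H$ be a one-periodic Hamiltonian on a closed, weakly monotone manifold
$M$. Let $x$ be a homologically non-trivial one-periodic orbit of $H$,
representing the conjugacy class of $\alpha\in\pi_1(M)$. Assume that one of the
following conditions holds:
\begin{itemize}
\item[(a)] there is a group homomorphism $\rho\colon\pi_1(M)\to G$ such that
$\rho(\alpha)\neq1$, and either $\rho(\alpha)$ has finite order or $G$ has
unique roots;
\item[(b)] the powers $\alpha^p$, for $p$ prime, meet infinitely many conjugacy
classes.
\end{itemize}
Then $H$ has infinitely many simple non-contractible periodic orbits. Moreover,
in case {\rm(a)}, if $H$ has finitely many non-contractible one-periodic
orbits, then it has a simple $p$-periodic orbit in the class of $\alpha^p$ for
every sufficiently large prime $p$.
\end{Theorem}

Condition (a) holds for every non-trivial element of finite order and for every
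element which survives in a finite quotient. Condition (b) holds whenever
$\alpha$ has positive stable word length, because this length is homogeneous
and invariant under conjugation. Elements of infinite order in hyperbolic and
CAT(0) groups have positive stable length; see \cite[Chapter III.$\Gamma$]{BH}.
Hence we have

\begin{Corollary}
\label{cor:nc}
Let $M$ be closed and weakly monotone. Assume that $\pi_1(M)$ is residually
finite, hyperbolic or CAT(0), or has unique roots. Then every Hamiltonian on
$M$ with a homologically non-trivial, non-contractible periodic orbit has
infinitely many simple non-contractible periodic orbits.
\end{Corollary}

Here an orbit of period $m$ is handled by applying the theorem to the $m$th
iteration of the Hamiltonian.

\begin{Example}
The corollary applies whenever $\pi_1(M)$ is finite, polycyclic or linear. For
an Enriques surface, or any other four-manifold with finite non-trivial
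fundamental group, all classes in $H_1(M;\Z)$ are torsion. Thus no orbit on
these manifolds meets the homological hypothesis of \cite{BSWX,Gu,Su}.
\end{Example}

\begin{Remark}
Two cases of the conjecture are not settled here. We do not treat manifolds
which are not weakly monotone. Nor do we treat a class $\alpha\neq1$ violating
both (a) and (b). Such a class has infinite order and dies in every finite
quotient of $\pi_1(M)$, and its powers with prime exponent lie in finitely many
conjugacy classes.
\end{Remark}

\subsection{Periodic points which are not fixed}

On $S^2$ the second question is answered by Franks' theorem \cite{Fr}. In
higher dimensions the Hofer--Zehnder conjecture has been proved, with orbits
counted homologically, when the quantum homology is semisimple (Shelukhin
\cite{Sh}; see also \cite{AL}) and for toric manifolds \cite{BX}. At the other
extreme are the manifolds satisfying the Conley conjecture, such as those in
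\cite{GG:gaps}, where there are always infinitely many periodic points. Our
second theorem needs no information about the quantum homology.

\begin{Theorem}
\label{thm:nf}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed, weakly monotone
manifold. Assume that, for some $m$, the map $\varphi^m$ has a homologically
non-trivial fixed point which is not fixed by $\varphi$. Then $\varphi$ has
infinitely many periodic points. Moreover, if $\varphi^m$ has finitely many
fixed points, then $\varphi^m$ has a point of minimal period $p$ for every
sufficiently large prime $p$.
\end{Theorem}

Recall that $\varphi$ is \emph{strongly non-degenerate} if all its iterations
are non-degenerate.

\begin{Corollary}
If a strongly non-degenerate Hamiltonian diffeomorphism of a closed, weakly
monotone manifold has finitely many periodic points, then all of them are fixed
points.
\end{Corollary}

\subsection{Lifts to a covering}

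The starting point of a non-contractible one-periodic orbit is no longer fixed
once the flow is lifted to a suitable covering. For this reason, Theorem
\ref{thm:nf} and case (a) of Theorem \ref{thm:nc} are instances of one result.

\begin{Theorem}
\label{thm:main}
Let $H$ be a one-periodic Hamiltonian on a closed, weakly monotone manifold
$M$, and let $\hM\to M$ be a regular covering with deck group $G$. Let $x$ be a
homologically non-trivial $m$-periodic orbit with a lift
$\hat x\colon\R\to\hM$, and define $a\in G$ by $\hat x(t+m)=a\hat x(t)$. Assume
that
\begin{itemize}
\item[(i)] $H$ has finitely many $m$-periodic orbits, or $x$ is
non-contractible and $H$ has finitely many non-contractible $m$-periodic
orbits;
\item[(ii)] $a$ has finite order (possibly $a=1$) or $G$ has unique roots;
\item[(iii)] $\hat x(1)\neq\hat x(0)$.
\end{itemize}
Then, for every sufficiently large prime $p$, there is an $mp$-periodic orbit
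of $H$ which is freely homotopic to $x^p$ and is not $m$-periodic.
\end{Theorem}

The proof has two ingredients. The first, Proposition \ref{prop:gap}, says that
the time-one map acts on the Floer complex of the $T$th iteration by an
automorphism which is homotopic to the identity, with a loss of action bounded
independently of $T$. As in the bounded gap theorem of
\cite[Section 4]{GG:gaps}, this is proved by comparing the iterations $T$ and
$T+1$. The action of the time shift on filtered Floer homology was studied by
Polterovich and Shelukhin \cite{PS}.

The second ingredient, Proposition \ref{prop:sum}, is a direct sum
decomposition in the spirit of \cite[Section 5.1]{GG:gaps}. If no new orbits of
period $mp$ appear, the local complex of $x^p$ splits off modulo $p$ on an
action range proportional to $p$. This is a form of Smith theory for Floer
homology, as developed in \cite{Se:pants,ShZ} and applied to periodic orbits in
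\cite{Sh,Su,BSWX}. We need a version for coverings, which we prove directly by
an equivariant transversality argument of the kind used in \cite{KS}.

\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes conventions and lists the standard facts from
Floer theory that we use. In Section \ref{sec:proofs} we state the two
propositions and deduce the theorems from them. The propositions are proved,
independently of each other, in Sections \ref{sec:gap} and \ref{sec:sum}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and basic definitions}

The manifold $M$ is monotone if $[\omega]=\lambda c_1(M)$ on $\pi_2(M)$ for
some $\lambda\geq0$. Our weak monotonicity is condition $(W^+)$ of
\cite{Se:pi1}. It is slightly stronger than the condition in \cite{HS}, and it
permits almost complex structures depending on both coordinates of the
cylinder. Fix once and for all an $\omega$-compatible almost complex structure
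$J_*$.

For a $T$-periodic Hamiltonian $F$, the vector field $X_F$ is given by
$i_{X_F}\omega=-dF_t$, its flow is $\varphi_F^t$, and
$$
\|F\|=\int_0^T\max_M|F_t|\,dt.
$$
Periods are positive integers. A one-periodic Hamiltonian $K$, regarded as
$T$-periodic, is denoted by $K^{(T)}$, and $y^k$ is the $k$th iteration of an
orbit $y$. An orbit is \emph{simple} if it is not an iteration of an orbit of
smaller period. The free homotopy class of $y$ is $[y]$. The lift of
$\varphi_F^t$ to the covering $\hM$ which starts at the identity is
$\hphi_F^t$, and $\hphi_K=\hphi_K^1$.

After a change of time, the Hamiltonian $H$ in our theorems vanishes for $t$
near $\Z$. We assume this from now on. A one-periodic Hamiltonian $K$ will be
called \emph{generic} if it vanishes for $t$ near $\Z$ and $\varphi_K^1$ is
strongly non-degenerate. By \cite{Ro}, $H$ is a $C^\infty$-limit of generic
Hamiltonians.

\subsection{The Floer complex on a covering}
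\label{sec:floer}

We refer to \cite{HS,MS,Se:pi1} for the constructions in this subsection, to
\cite{FH} for signs, and to \cite{OP} for Floer complexes on coverings. Passing
to a covering involves no new moduli spaces. One only records where the lift of
each solution ends.

Let $\F$ be a field. Let $\Lambda$ be the field of series $\sum c_iq^{e_i}$
with $c_i\in\F$ and real exponents $e_i\to\infty$. Its valuation $\nu$ is the
smallest exponent which occurs, and $\nu(0)=\infty$.

Fix a free homotopy class $\fc$ of loops in $M$, a non-degenerate $T$-periodic
Hamiltonian $F$, and a regular $T$-periodic family $J$ of compatible almost
complex structures. The generators of $\CF(F)=\CF(F,J;\fc)$ are the lifts
$\hat y\colon\R\to\hM$ of the $T$-periodic orbits in $\fc$. We identify
$\hat y$ with the point $\hat y(0)$. The complex consists of the sums
$\sum\lambda_{\hat y}\hat y$ with $\lambda_{\hat y}\in\Lambda$ and
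$\nu(\lambda_{\hat y})\to\infty$. The differential $\p$ counts lifts of
index-one solutions $u\colon\R\times\R/T\Z\to M$ of
\begin{equation}
\label{eq:floer}
\p_su+J_t(u)\big(\p_tu-X_{F_t}(u)\big)=0,
\end{equation}
up to translation in $s$, with weight $\pm q^{E(u)}$, where
$E(u)=\int|\p_su|^2\,ds\,dt$.

For a linear map $\Phi$ between such complexes, $\nu(\Phi)$ is the infimum of
the valuations of its matrix entries. We write $\Phi\simeq_c\Phi'$ if
$$
\Phi-\Phi'=\p h+h\p\quad\text{with}\quad\nu(h)\geq-c.
$$
For fixed $c$ this is an equivalence relation, since
$\nu(h+h')\geq\min\{\nu(h),\nu(h')\}$. It is preserved by composition with
chain maps of non-negative valuation. A chain isomorphism $\Phi$ \emph{covers}
a bijection $f$ of $\hM$ if $\nu(\Phi^{\pm1})\geq0$ and, for every generator
$z$, we have $\Phi(z)=\pm f(z)$ up to terms of positive valuation.

We use three kinds of maps.

\begin{itemize}
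\item[(F1)] \emph{Continuation.} A solution $u$ of the continuation equation
for a homotopy $F^s$ from $F$ to $F'$, with limits $y_\pm$, is counted with
weight $\pm q^{e(u)}$, where
$$
e(u)=\int u^*\omega+\int_0^T\big(F_t(y_-)-F'_t(y_+)\big)\,dt
=E(u)-\int(\p_sF^s)(u)\,ds\,dt.
$$
Let $c>\|F-F'\|$. A small perturbation of the linear homotopy gives a chain map
$\Psi\colon\CF(F)\to\CF(F')$ with $\nu(\Psi)\geq-c$, unique up to $\simeq_c$.
The reverse map $\Psi'$ satisfies $\Psi'\Psi\simeq_{2c}\id$. When $F=F'$ and
only $J$ is varied, we obtain isomorphisms covering the identity. These
\emph{changes of $J$} compose functorially up to $\simeq_0$ and commute with
$\Psi$ up to $\simeq_c$.

\item[(F2)] \emph{Reparametrization.} Let $\theta\colon\R\to\R$ be smooth and
non-decreasing, with $\theta(0)=0$ and $\theta(t+T')=\theta(t)+T$. Then
$F^\theta_t=\theta'(t)F_{\theta(t)}$ is $T'$-periodic. If $\theta$ is linear,
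rescaling the cylinder identifies the Floer equations of $F$ and $F^\theta$. If
$T'=T$, the contractible loop $\varphi_F^{\theta(t)}(\varphi_F^t)^{-1}$ does
so, provided that $J$ is pushed forward by the loop. Combining the two, we get
for any $\theta$ a family $J^\theta$ and an energy-preserving identification of
the trajectories of $(F,J)$ with those of $(F^\theta,J^\theta)$, depending
smoothly on $\theta$. The resulting isomorphism $\CF(F)\to\CF(F^\theta)$ covers
the identity.

\item[(F3)] \emph{Time shift.} The substitution $t\mapsto t+j$ gives an
isomorphism
$$
S^j\colon\CF(F_t,J_t;\fc)\to\CF(F_{t+j},J_{t+j};\fc)
$$
covering $\hphi_F^j$. It takes a continuation map to the continuation map of
the shifted data.
\end{itemize}

As for signs, each orbit has an orientation line and each index-one trajectory
induces an isomorphism between the lines of its ends. These data are natural
under time shifts. In particular, if a cyclic group of shifts of odd order
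preserves $(F,J)$ and fixes two orbits, it acts trivially on their lines, and
hence preserves the signs of the trajectories between them.

\subsection{Trajectories of small energy}

The following fact is well known. We include the argument because the order of
the quantifiers matters.

\begin{Lemma}
\label{lem:small}
Let $\CC$ be a set of free homotopy classes containing, in total, finitely many
$k$-periodic orbits of $H$. There is $\eps>0$ with the following property. For
every $\delta>0$ and every $k$-periodic pair $(K,J)$ sufficiently
$C^\infty$-close to $(H,J_*)$, each $k$-periodic Floer trajectory of $(K,J)$ in
$\CC$ of energy at most $\eps$ is uniformly $\delta$-close in $C^1$ to
$(s,t)\mapsto y(t)$, for one of these orbits $y$.
\end{Lemma}

\begin{proof}
Choose small disjoint neighborhoods of the orbits in the loop space, on which
the action is single-valued. By Gromov--Floer compactness there is $\eps>0$,
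less than the area of any non-constant $J_*$-holomorphic sphere, such that
every solution for $(H,J_*)$ in $\CC$ of energy at most $\eps$ stays in one of
these neighborhoods. Such a solution has the same limit at both ends, so it has
zero energy and is independent of $s$.

Now let $(K_i,J_i)\to(H,J_*)$, let $u_i$ be trajectories of energy at most
$\eps$, and let $s_i\in\R$. No bubbling is possible. Thus a subsequence of
$u_i(\cdot+s_i,\cdot)$ converges in $C^\infty_{\mathrm{loc}}$ to one of the
orbits. This gives the required estimate near each value of $s$. The orbit does
not depend on $s$ because $\R$ is connected.
\end{proof}

\subsection{Local Floer homology}
\label{sec:local}

Let $y$ be an isolated $k$-periodic orbit of $H$, and let $U$ be a small
tubular neighborhood of its graph in $\R/k\Z\times M$. For a non-degenerate $K$
close to $H$, the orbits and Floer trajectories of $K$ with graphs in $U$ form
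a finite complex over $\Z$. Its homology with coefficients in $\F$ is the local
Floer homology $\HF(y;\F)$; see \cite{GG:gaps,GG:gap}. We ignore the grading
and use the following facts.

\begin{itemize}
\item[(LF1)] By the universal coefficient theorem,
$\dim\HF(y;\F_p)\geq\dim\HF(y;\Q)$, with equality for all large primes $p$.

\item[(LF2)] Call a prime $p$ \emph{admissible} for $y$ if no eigenvalue
$\lambda\neq1$ of the linearized return map of $y$ satisfies $\lambda^p=1$. All
large primes are admissible. For such $p$, the orbit $y^p$ is isolated and
$\HF(y^p;\F)\cong\HF(y;\F)$ for every field $\F$; see
\cite[Theorem 1.1]{GG:gap} and \cite[Section 4.2]{GG:gaps}.

\item[(LF3)] The energy of a trajectory in $U$ is the difference of the local
actions of its ends. These actions can be normalized to tend to zero as
$K\to H$. Hence, after multiplying the generators by powers of $q$ with
exponents tending to zero, the local complex with weights $q^{E(u)}$ becomes
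the unweighted one tensored with $\Lambda$. Its homology is
$\HF(y;\F)\otimes\Lambda$.
\end{itemize}

\section{Existence of infinitely many periodic orbits}
\label{sec:proofs}

\subsection{Bounded and growing gaps}

The first proposition holds for every covering, every class $\fc$ and every
ground field.

\begin{Proposition}[Bounded gap]
\label{prop:gap}
Let $K$ be generic. For every $T\geq1$ and every regular $J$, the complex
$\CF(K^{(T)},J;\fc)$ has an automorphism $D$ which covers $\hphi_K$ and
satisfies
$$
D\simeq_C\id,\quad\text{where}\quad C=6\|K\|+2.
$$
\end{Proposition}

Here $\|K\|$ is taken over one period, so $C$ is independent of $T$.

\begin{Proposition}[Direct sum decomposition]
\label{prop:sum}
In the setting of Theorem \ref{thm:main}, assume only {\rm(i)} and {\rm(ii)}.
There is $\eps>0$ such that the following holds for every sufficiently large
prime $p$. Set $\fc=[x^p]$ and $\F=\F_p$, and assume that every $mp$-periodic
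orbit of $H$ in $\fc$ is $m$-periodic.

Then, for every generic $K$ sufficiently close to $H$, there are a regular $J$,
a finite set $X$ of generators of $\CF(K^{(mp)},J;\fc)$, and a differential
$\p_X$ on the span of $X$ with non-zero homology, such that
\begin{equation}
\label{eq:sum}
\nu(\p\iota-\iota\p_X)\geq p\eps
\quad\text{and}\quad
\nu(\pi\p-\p_X\pi)\geq p\eps.
\end{equation}
Here $\iota$ is the inclusion of the span of $X$ and $\pi$ is the coordinate
projection onto it. The set $X\subset\hM$ shrinks to $\hat x(0)$ as $K\to H$.
\end{Proposition}

The two statements are played against each other by means of the next lemma.

\begin{Lemma}
\label{lem:clash}
In the setting of Proposition \ref{prop:sum}, let $D$ be a chain endomorphism
of $\CF(K^{(mp)},J;\fc)$ with $\nu(\pi D\iota)>0$. If $D\simeq_c\id$, then
$c\geq p\eps$.
\end{Lemma}

\begin{proof}
Suppose that $\id-D=\p h+h\p$ with $\nu(h)>-p\eps$, and set $h_X=\pi h\iota$.
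Then
$$
\p_Xh_X+h_X\p_X=\id-R,
$$
where
$$
R=\pi D\iota+(\pi\p-\p_X\pi)h\iota+\pi h(\p\iota-\iota\p_X).
$$
By \eqref{eq:sum}, $\nu(R)>0$, and so $\id-R$ is invertible. A complex with a
null-homotopic automorphism is acyclic, whereas $\p_X$ has non-zero homology.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $p$ be large enough for Proposition \ref{prop:sum} and such that
$p\eps>6\|H\|+3$. Suppose that every $mp$-periodic orbit in $[x^p]$ is
$m$-periodic. Take a generic $K$ so close to $H$ that the proposition applies,
that $6\|K\|+2<p\eps$, and that
$$
\hphi_K(X)\cap X=\emptyset.
$$
The last requirement can be met because $X$ shrinks to $\hat x(0)$ while
$\hphi_K(X)$ shrinks to $\hat x(1)\neq\hat x(0)$. The automorphism $D$ of
Proposition \ref{prop:gap}, with $T=mp$, covers $\hphi_K$. Therefore
$\nu(\pi D\iota)>0$. Since $D\simeq_C\id$ with $C<p\eps$, this contradicts
Lemma \ref{lem:clash}. \qed

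\subsection{Proof of Theorem \ref{thm:nf}}

We may assume that $\varphi^m$ has finitely many fixed points. Apply Theorem
\ref{thm:main} to the trivial covering $\hM=M$. For every large prime $p$ it
gives a fixed point of $\varphi^{mp}$ which is not fixed by $\varphi^m$. \qed

\subsection{Proof of Theorem \ref{thm:nc}}

We may assume that $H$ has finitely many non-contractible one-periodic orbits.

In case (a), replace $G$ by the image of $\rho$ and apply Theorem
\ref{thm:main}, with $m=1$, to the covering associated with $\ker\rho$. The
element $a$ is conjugate to $\rho(\alpha)\neq1$, so (i)--(iii) hold. For every
large prime $p$ we get a $p$-periodic orbit in $[x^p]$ which is not
one-periodic, and hence is simple. It is non-contractible for large $p$,
because $\alpha^p=1$ for at most one prime.

In case (b) we compare consecutive prime iterations, as in \cite{Gu,GG:nc,Su},
using the trivial covering. Suppose that $H$ has finitely many simple
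non-contractible orbits. Then, for every large prime $p$, all non-contractible
$p$-periodic orbits are one-periodic. Let $V$ be the finite set of
homologically non-trivial, non-contractible one-periodic orbits, and set
$$
V_p=\{[y^p]\mid y\in V\}.
$$
Denote by $p'$ the prime preceding $p$. We claim that $V_p\subset V_{p'}$ for
all large $p$. It follows from the claim that the union of all $V_p$ is finite.
As $x\in V$, this contradicts (b).

To prove the claim, suppose that $\fc=[y^p]\notin V_{p'}$, where $y\in V$. For
large $p$ the class $\fc$ is non-trivial, and every $p'$-periodic orbit in
$\fc$ has the form $z^{p'}$ with $z$ non-contractible and $z\notin V$. By (LF1)
and (LF2), all these orbits have zero local homology over $\F=\F_p$.

Let $K$ be generic and close to $H$, and form $\CF(K^{(p')};\fc)$ with an
almost complex structure close to $J_*$. Write its differential as
$\p=\p_0+\p_1$, where $\p_0$ is the sum of the local differentials. By Lemma
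\ref{lem:small}, $\nu(\p_1)\geq\kappa$ for some $\kappa>0$ independent of $K$.
By (LF3), once $K$ is close enough to $H$ there is $h_0$ with
$$
\p_0h_0+h_0\p_0=\id\quad\text{and}\quad\nu(h_0)>-\min\{\kappa,1\}.
$$
The chain map $L=\p h_0+h_0\p$ then satisfies $\nu(L-\id)>0$, and the homotopy
$L^{-1}h_0$ shows that $\id\simeq_10$ on $\CF(K^{(p')};\fc)$.

By (F2), the same is true for the $p$-periodic Hamiltonian equal to $K$ on
$[0,p']$ and to zero on $[p',p]$. Let $\Psi$ and $\Psi'$ be the continuation
maps from $K^{(p)}$ to this Hamiltonian and back, and set $c=(p-p')\|K\|+1$. On
$\CF(K^{(p)};\fc)$ we obtain
$$
\id\simeq_{2c}\Psi'\Psi\simeq_{2c+1}0.
$$
Apply Proposition \ref{prop:sum} to $y$, with $m=1$, and Lemma \ref{lem:clash}
to $D=0$. This gives $2c+1\geq p\eps$, where $\eps>0$ can be taken to be the
same for all $y\in V$. However, $p-p'=o(p)$ by the prime number theorem. Thus
$p$ is bounded, which proves the claim and the theorem. \qed

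\section{The bounded gap for the time shift}
\label{sec:gap}

In this section we prove Proposition \ref{prop:gap}. We regard $K^{(T)}$ as a
Hamiltonian of period $T+1$ which pauses for one unit of time. Filling in the
pause has bounded cost, and so does moving it by one step. It follows that
continuation intertwines the time shifts for the periods $T$ and $T+1$. These
periods differ by one, and this forces the shift to be homotopic to the
identity.

\subsection{Moving the pause}

Set $F=K^{(T+1)}$ and $c=3\|K\|+1$. For $j=0,1$, let $F^j$ be the
$(T+1)$-periodic Hamiltonian which is zero for $t\in[j,j+1]$ and equals $K$ on
the rest of $[0,T+1]$. Then $F^j=(K^{(T)})^{\theta_j}$, where
$$
\theta_j(t)=
\begin{cases}
t,&0\leq t\leq j,\\
j,&j\leq t\leq j+1,\\
t-1,&j+1\leq t\leq T+1.
\end{cases}
$$
Since $K$ vanishes near integer times, the corners of $\theta_j$ can be
smoothed without changing $F^j$. For $\sigma\in[0,1]$ set
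$$
\theta_\sigma=(1-\sigma)\theta_0+\sigma\theta_1
\quad\text{and}\quad
F^\sigma=(K^{(T)})^{\theta_\sigma}.
$$
The Hamiltonians $F^\sigma$ and $F$ agree for $t\in[2,T+1]$. On $[0,2]$ their
norms are $\|K\|$ and $2\|K\|$, respectively. Hence
\begin{equation}
\label{eq:cost}
\|F-F^\sigma\|\leq3\|K\|<c\quad\text{for all }\sigma\in[0,1].
\end{equation}

Equip $F^\sigma$ with $J^{\theta_\sigma}$, and $F$ with any regular almost
complex structure. By (F2), all the complexes $\CF(F^\sigma)$ are identified
with $\CF(K^{(T)},J;\fc)$ by isomorphisms covering the identity. It is thus
enough to construct $D$ on $\CF(F^0)$. Let $P\colon\CF(F^0)\to\CF(F^1)$ be the
identification, and let $\Psi_j\colon\CF(F^j)\to\CF(F)$ be the continuation
maps.

\begin{Lemma}
\label{lem:pause}
We have $\Psi_1P\simeq_c\Psi_0$.
\end{Lemma}

\begin{proof}
Consider the pairs $(\sigma,u)$, where $u$ solves the continuation equation for
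a generic small perturbation of the linear homotopy from $F^\sigma$ to $F$. The
Floer equations at the negative end are all identified by (F2). In particular,
they are regular for every $\sigma$ and have the same trajectories. The usual
homotopy of homotopies argument therefore applies, and the count $h$ of
isolated pairs satisfies $\Psi_1P-\Psi_0=\p h+h\p$. The exponent $e(u)$ is
locally constant on the parametrized moduli spaces, because reparametrizing an
orbit sweeps out no area and does not change the integral of the Hamiltonian.
By (F1) and \eqref{eq:cost}, $e(u)\geq-c$ for every solution. Thus
$\nu(h)\geq-c$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:gap}}

We have $F_{t+1}=F_t$ and $F^1_{t+1}=F^0_t$. Following the time shift $S^1$ by
a change of $J$, we obtain isomorphisms
$$
A\colon\CF(F)\to\CF(F)
\quad\text{and}\quad
A'\colon\CF(F^1)\to\CF(F^0).
$$
Both cover $\hphi_K$, since $F=F^1=K$ on $[0,1]$. By (F1) and (F3),
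$A\Psi_1\simeq_c\Psi_0A'$. Set $B=A'P$. This is an automorphism of $\CF(F^0)$
covering $\hphi_K$, and Lemma \ref{lem:pause} gives $A\Psi_0\simeq_c\Psi_0B$.
The maps $A$ and $B$ have non-negative valuation, so this relation can be
iterated without changing $c$:
\begin{equation}
\label{eq:iterate}
A^{T+1}\Psi_0\simeq_c\Psi_0B^{T+1}.
\end{equation}

The shift $\Sigma=S^{T+1}$ by a full period preserves all the data involved. It
acts on both $\CF(F)$ and $\CF(F^0)$ and commutes with $\Psi_0$. On $\CF(F^0)$
it covers $\hphi_{F^0}^{T+1}=(\hphi_K)^T$. On $\CF(F)$, the map $A^{T+1}$ is
$\Sigma$ followed by a sequence of changes of $J$ which begins and ends at the
same almost complex structure. Hence $A^{T+1}\simeq_0\Sigma$, and
\eqref{eq:iterate} becomes
$$
\Psi_0\Sigma\simeq_c\Psi_0B^{T+1}.
$$
Compose this with the reverse continuation map $\Psi_0'$. Since
$\nu(\Psi_0')\geq-c$ and $\Psi_0'\Psi_0\simeq_{2c}\id$, we get
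$\Sigma\simeq_{2c}B^{T+1}$. Therefore
$$
D=\Sigma^{-1}B^{T+1}
$$
covers $(\hphi_K)^{-T}(\hphi_K)^{T+1}=\hphi_K$ and satisfies
$D\simeq_{2c}\id$. \qed

\section{Direct sum decomposition modulo a prime}
\label{sec:sum}

It remains to prove Proposition \ref{prop:sum}. The plan is to compute the
low-energy part of the differential with an $m$-periodic almost complex
structure. The shift by $m$ then permutes the non-local trajectories freely,
and their contributions cancel modulo $p$.

\subsection{The choice of constants}

Let $\CC$ be the set of all free homotopy classes if the first alternative in
(i) holds, and the set of non-trivial classes otherwise. The set $Y$ of
$m$-periodic orbits of $H$ in $\CC$ is finite and contains $x$. Let $\eps$ be
given by Lemma \ref{lem:small} with $k=m$. Every sufficiently large prime $p$
has the following properties:
\begin{itemize}
\item[(P1)] $p$ is odd and admissible for all $y\in Y$;
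\item[(P2)] every loop whose $p$th iteration lies in $\fc=[x^p]$ belongs to
$\CC$;
\item[(P3)] if a lift of some $y\in Y$ satisfies $\hat y(t+m)=b\hat y(t)$ and
$b^p=a^p$, then $b=a$.
\end{itemize}
For (P2), note that if $x$ is non-contractible, then $x^p$ is contractible for
at most one prime. Property (P3) is clear when $G$ has unique roots. Suppose
that $a$ has finite order. The elements $b$ in question lie in finitely many
conjugacy classes, so we may take $p$ larger than all the finite orders
occurring among them. If $b^p=a^p$, then $b$ has finite order. Choose $l$ with
$pl\equiv1$ modulo the orders of $a$ and $b$. Then $b=b^{pl}=a^{pl}=a$.

Fix such a prime, set $T=mp$, and assume that all $T$-periodic orbits of $H$ in
$\fc$ are $m$-periodic. Choose disjoint tubular neighborhoods
$U_y\subset\R/m\Z\times M$ of the graphs of the orbits $y\in Y$, small enough
to define the local Floer homology of $y^p$. A $T$-periodic trajectory $u$ is
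\emph{local} if the image of
$$
\tilde u(s,t)=\big(t\bmod m,\,u(s,t)\big)
$$
lies in some $U_y$. From now on $K$ is generic and close to $H$. How close it
has to be may depend on $p$.

\begin{Lemma}
\label{lem:orbits}
Every $T$-periodic orbit of $K$ in $\fc$ is $m$-periodic and close to an orbit
from $Y$.
\end{Lemma}

\begin{proof}
By compactness and (P2), such an orbit is close to $y^p$ for some $y\in Y$. We
now use the argument of Shub and Sullivan \cite{SS}. In a chart near $y(0)$,
write $f=\varphi_K^m$ and let $W$ be the derivative of $\varphi_H^m$ at $y(0)$.
For $z$ near $y(0)$ we have $f^{i+1}(z)-f^i(z)=W_i(f(z)-z)$, where $W_i$ is the
average of $df^i$ over the segment from $z$ to $f(z)$. Thus
$$
f^p(z)-z=(W_0+\dots+W_{p-1})\big(f(z)-z\big).
$$
The matrix on the right is close to $I+W+\dots+W^{p-1}$, which is invertible by
(P1). Hence $f^p(z)=z$ implies $f(z)=z$.
\end{proof}

\subsection{Equivariant transversality}

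Let $J$ be $m$-periodic, and let $u$ be a $T$-periodic Floer trajectory of
$(K,J)$ in $\fc$. Its limits are $m$-periodic by Lemma \ref{lem:orbits}. Call a
point $\zeta\in\R\times\R/T\Z$ \emph{injective} if $\p_su(\zeta)\neq0$, if
$\zeta$ is the only preimage of $\tilde u(\zeta)$, and if $\tilde u(\zeta)$ is
not on the graph of either limit.

\begin{Lemma}
\label{lem:injective}
If $u$ is not $m$-periodic in $t$, its injective points form an open and dense
set.
\end{Lemma}

\begin{proof}
The trajectory $u$ depends on $s$, because its limits are $m$-periodic. By
\cite[Section 4]{FHS}, the zeros of $\p_su$ are discrete, and there is an open
dense set of points $(s,t)$ at which $\p_su\neq0$ and $u(s,t)$ differs from
$u(s',t)$ for all $s'\in[-\infty,\infty]$, $s'\neq s$. Fix $0<j<p$ and set
$w(s,t)=u(s,t+jm)$. This is a solution of the same equation with the same
limits. The condition $u(s,t)\notin w([-\infty,\infty],t)$ is open, and we need
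to show that it is dense.

If it is not, then $u(s,t)\in w(\R,t)$ on some open disk. The complement of the
zeros of $\p_sw$ is covered by countably many closed disks on which
$(s,t)\mapsto(t,w(s,t))$ is an embedding. The zeros themselves occupy countably
many values of $t$. By Baire's theorem, on a smaller open disk we have
$u(s,t)=w(r(s,t),t)$ with $r$ smooth and $\p_sw\neq0$. Substituting this into
\eqref{eq:floer} yields
$$
(\p_sr-1)\,\p_sw+(\p_tr)\,J\p_sw=0.
$$
Thus $r(s,t)=s+s_0$. By unique continuation \cite[Section 3]{FHS},
$u(s,t)=u(s+s_0,t+jm)$ everywhere. Applying this $p$ times, we find that
$u(s,t)=u(s+ps_0,t)$. The energy of $u$ is finite and positive, so $s_0=0$.
Then $u$ has periods $jm$ and $pm$, and hence period $m$, contrary to the
assumption.
\end{proof}

\begin{Lemma}
\label{lem:regular}
If $K$ is sufficiently close to $H$, there is an $m$-periodic $J$ close to
$J_*$ such that, for $T$-periodic trajectories in $\fc$ of energy at most
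$p\eps$, the following holds:
\begin{itemize}
\item[(1)] every $m$-periodic trajectory is local;
\item[(2)] every trajectory is regular;
\item[(3)] no $J_t$-holomorphic sphere has negative Chern number, and no
non-constant $J_t$-holomorphic sphere of Chern number zero meets, at time $t$,
a periodic orbit in $\fc$ or a trajectory of index one.
\end{itemize}
\end{Lemma}

\begin{proof}
Suppose first that $u$ is the $p$-fold cover of an $m$-periodic trajectory $v$.
Then $E(v)\leq\eps$, and $v$ lies in $\CC$ by (P2). By Lemma \ref{lem:small},
$v$ is as $C^1$-close as we wish to some $y\in Y$ when $(K,J)$ is close to
$(H,J_*)$. This proves (1).

In an $m$-periodic unitary trivialization near $y$, the linearized operator at
$u$ is
$$
\p_s+i\p_t+Z(s,t)\colon W^{1,2}\to L^2.
$$
Here $Z$ is $m$-periodic in $t$ and uniformly close to the matrix $Z_0(t)$
which corresponds to $(H,J_*)$ and $y$. The operator commutes with the shift by
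$m$. It is therefore the direct sum of its restriction to $m$-periodic
sections, which is the linearized operator at $v$, and its restriction to
sections with zero average over the $p$ shifts. By (P1), every $T$-periodic
element of the kernel of the self-adjoint operator $i\p_t+Z_0$ is $m$-periodic.
Hence $\p_s+i\p_t+Z_0$ is invertible on sections with zero average, and so is
its small perturbation $\p_s+i\p_t+Z$. Consequently, $u$ and $v$ have the same
index, and $u$ is regular whenever $v$ is. For such $u$, assertions (2) and (3)
follow from the standard theory in period $m$, for a residual set of
$m$-periodic $J$. The same theory gives the parts of (3) concerning negative
Chern numbers and periodic orbits.

Next consider the trajectories which are not $m$-periodic. By Lemma
\ref{lem:injective}, the proof of \cite[Theorem 5.1]{FHS} works within the
space of $m$-periodic $J$. Indeed, let $\eta$ annihilate the image of the
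universal linearized operator at $(u,J)$. If $\zeta$ is injective, a variation
of $J$ supported near $\tilde u(\zeta)\in\R/m\Z\times M$ changes the equation
only near $\zeta$. Since $\p_su(\zeta)\neq0$, the change can have any direction
there. Thus $\eta(\zeta)=0$, and $\eta=0$ by density.

The same argument, with a point constraint at $(s_0,t_0)$, shows that
evaluation at $(s_0,t_0)$ is a submersion on the universal moduli space. Only
variations of $J$ vanishing near $t_0\bmod m$ are needed for this, and they do
not affect $J_{t_0}$-holomorphic spheres. By the Sard--Smale theorem, for a
residual set of $m$-periodic $J$ these trajectories are regular and transverse
to the families of simple spheres. The spheres of Chern number zero sweep out a
set of codimension at least four in $\R/m\Z\times M$, while the trajectories of
index one sweep out a set of dimension two. Hence the two sets are disjoint.
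This completes the proof of (2) and (3).
\end{proof}

\subsection{Proof of Proposition \ref{prop:sum}}

Let $J$ be as in Lemma \ref{lem:regular}. Consider index-one trajectories in
$\fc$ of energy at most $p\eps$ for a sequence of $T$-periodic almost complex
structures converging to $J$. A subsequence converges to a broken trajectory
with bubbles. By (2) and (3), each non-trivial cylinder in the limit has
positive index and each bubble contributes a non-negative even number to the
total index. Thus there is one non-trivial cylinder, and all bubbles have Chern
number zero. By (3), there are no bubbles.

It follows that $J$ has finitely many such trajectories, up to translation. It
also follows that, for a regular $T$-periodic $J'$ close to $J$, they
correspond bijectively to those of $J'$, with the same signs, energies and
homotopy classes. We take $J'$ as the almost complex structure in the
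proposition. The terms of $\p$ with exponent at most $p\eps$ can then be
computed using $J$.

Let $X$ be the set of lifts, close to $\hat x$, of the $T$-periodic orbits of
$K$ in $U_x$. Let $\p_X$ count the trajectories in $U_x$. These have small
energy, and they lift to trajectories between elements of $X$. By (LF3), the
homology of $\p_X$ is $\HF(x^p;\F_p)\otimes\Lambda$. It is non-zero by (LF1)
and (LF2), because $x$ is homologically non-trivial.

To prove \eqref{eq:sum}, fix generators $\hat y_-$ and $\hat y_+$, at least one
of them in $X$, and a number $e\leq p\eps$. Let $\mathcal M$ be the finite set
of lifts $\hat u\colon\R\times\R\to\hM$, going from $\hat y_-$ to $\hat y_+$,
of non-local index-one trajectories of energy $e$, up to translation in $s$. We
must show that the signed count of $\mathcal M$ is divisible by $p$.

Assume that $\mathcal M\neq\emptyset$. By Lemma \ref{lem:orbits},
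$\hat y_\pm(t+m)=b_\pm\hat y_\pm(t)$, where $b_\pm\in G$ are the translations
of some lifts of orbits from $Y$. One of $b_\pm$ is equal to $a$. For
$\hat u\in\mathcal M$ there is $g\in G$ with $\hat u(s,t+T)=g\hat u(s,t)$.
Letting $s\to\pm\infty$, we get $b_-^p=g=b_+^p$. By (P3), $b_-=b_+=a$. Hence
the formula
$$
\hat u(s,t)\mapsto a^{-1}\hat u(s,t+m)
$$
defines an action of $\Z/p\Z$ on $\mathcal M$.

If an element of $\mathcal M$ were fixed, we would have $u(s,t+m)=u(s+s_0,t)$
for some $s_0$. As in the proof of Lemma \ref{lem:injective}, this forces
$s_0=0$. Then $u$ would be $m$-periodic, and hence local by Lemma
\ref{lem:regular}(1). Since $p$ is prime, the action is therefore free. Since
$p$ is odd, it preserves signs; see Section \ref{sec:floer}. Thus the signed
count of $\mathcal M$ is zero in $\F_p$. This proves \eqref{eq:sum} and the
proposition. \qed

\end{document}
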